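\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bz}{\bar\zeta}
\newcommand{\uC}{\underline C}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Exotic Spheres of Constant Mean Curvature in Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

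\begin{abstract}
In this article we construct exotic spheres immersed in Euclidean space as hypersurfaces of constant mean curvature, and in the round sphere as minimal hypersurfaces. More precisely, for every $m\ge2$ and every large odd $d$, we immerse the link of $z_0^d=z_1^2+\dots+z_m^2$ in $\R^{2m}$ with constant mean curvature, and in $\Sph^{2m}$ minimally. These links include all the Kervaire spheres, the first exotic example being a $9$-sphere in $\R^{10}$. In dimensions congruent to $3$ modulo $4$ they give rational homology spheres of infinitely many homotopy types. The hypersurfaces are obtained from $d$-fold branched covers of a round sphere by replacing the branching with Enneper surfaces of high order.

MSC 53A10, 53C42, 57R60.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The general framework}
A hypersurface has constant mean curvature (is CMC) when its volume is stationary under variations which preserve the enclosed volume. A basic question is which closed manifolds arise in this way in Euclidean space. In the embedded case Alexandrov \cite{Al} showed that only round spheres do. For immersed surfaces in $\R^3$, Hopf \cite{Ho} proved that a CMC sphere is round and asked whether other closed examples exist. Wente \cite{We} found tori, and Kapouleas \cite{K2,K3} found examples of every higher genus.

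In higher dimensions the question is far from settled. Hsiang, Teng and Yu \cite{Hs1,HTY} constructed CMC immersions of the standard sphere which are not round. Hsiang \cite{Hs2} also showed that Almgren's uniqueness theorem \cite{Am} for minimal spheres in $\Sph^3$ fails in higher dimensions. These examples come from ordinary differential equations. Recent examples in spheres, built on isoparametric families, are given by Firester and Tsiamis \cite{FT}. Gluing methods were carried to higher dimensions by Jleli \cite{Jl} and, with no symmetry assumption, by Breiner and Kapouleas \cite{BK}, who name the closed case as the next step. The pieces in \cite{BK} are round spheres and Delaunay hypersurfaces, so the manifolds obtained are punctured spheres and punctured connected sums of copies of $\Sph^1\times\Sph^{n-1}$.

One form of Hopf's question is left untouched by these constructions: \emph{must a CMC hypersurface homeomorphic to a sphere be diffeomorphic to it?} There is no topological obstruction, because every homotopy sphere is stably parallelizable \cite{KM} and therefore immerses in codimension one. On the other hand, an exotic sphere of dimension at least five cannot be embedded in codimension one. Moreover every flux of a homotopy sphere vanishes, so Delaunay necks cannot be used. The closest result known to us is due to W.-T.~Hsiang, W.-Y.~Hsiang and Sterling \cite{HHS}, who immersed Kervaire spheres minimally in round spheres in codimension two. We know of no earlier example in codimension one, either CMC or minimal.

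\subsection*{Brief discussion of the results}
For $m\ge2$ let $M_d$ be the Brieskorn manifold of dimension $n=2m-1$, that is the link of the singularity
\[
z_0^d=z_1^2+\dots+z_m^2 .
\]
The group $O(m)$ acts on it through the last $m$ coordinates.

\begin{theorem}[Main Theorem]\label{T:main}
Let $m\ge2$, $n=2m-1$, and $\kappa+H^2>0$. For every sufficiently large odd $d$ there is a smooth $O(m)$-equivariant immersion of $M_d$, of constant mean curvature $H$, into the simply connected $(n+1)$-dimensional space form of curvature $\kappa$. In particular $M_d$ has a CMC immersion into $\R^{n+1}$ and a minimal immersion into $\Sph^{n+1}$. The volumes of these immersions tend to infinity with $d$.
\end{theorem}

The condition $\kappa+H^2>0$ is necessary for the existence of any closed hypersurface of mean curvature $H$. We recall the following facts for odd $d$ \cite{Br,HM}.
\begin{itemize}
\item If $m$ is odd, then $M_d$ is homeomorphic to $\Sph^n$. It is the standard sphere if $d\equiv\pm1\pmod 8$, and the Kervaire sphere if $d\equiv\pm3\pmod8$.
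\item If $m$ is even, then $M_d$ is a rational homology sphere with $H_{m-1}(M_d)=\mathbb Z/d$. For $m=2$ it is the lens space $L(d,1)$.
\end{itemize}
The Kervaire sphere of dimension $n=4j+1\ge5$ is not diffeomorphic to $\Sph^n$ unless $n\in\{5,13,29,61,125\}$ \cite{KM,Bw,HHR}. The question above therefore has a negative answer.

\begin{corollary}
\begin{enumerate}
\item Let $n\equiv1\pmod4$, $n\ge9$, and $n\notin\{13,29,61,125\}$. There is a manifold homeomorphic but not diffeomorphic to $\Sph^n$ which has infinitely many noncongruent immersions into $\R^{n+1}$ with $H\equiv1$, and infinitely many noncongruent minimal immersions into $\Sph^{n+1}$.
\item Let $n\equiv3\pmod4$. Rational homology $n$-spheres of infinitely many homotopy types occur as CMC hypersurfaces of $\R^{n+1}$ and as minimal hypersurfaces of $\Sph^{n+1}$. For $n=3$ they include $L(d,1)$ for all large odd $d$.
\end{enumerate}
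\end{corollary}

The method uses the $O(m)$ symmetry and does not reach other exotic spheres, such as Milnor's. We do not decide whether every closed stably parallelizable manifold has a CMC immersion in codimension one.

\subsection*{Outline of the approach}
The construction has four ingredients.

(1). Let $P=z_1^2+\dots+z_m^2$. Then $M_d$ is the $d$-fold cover of $\Sph^n$ branched along the orbit $\{P=0\}$, so it is already CMC away from the branching. Dividing by $O(m)$, as in \cite{HL}, we obtain a surface with one branch point in a three-manifold. If $d=2k-1$, such a branch point is a limit of the Enneper surfaces
\begin{equation}\label{E:enneper}
\zeta\mapsto\bigl(r\zeta^d-R\bz,\ \tfrac{2\epsilon}k\Re\zeta^k\bigr)\in\C\times\R,\qquad R=\frac{\epsilon^2}{rd}.
\end{equation}

(2). To insert \eqref{E:enneper} we need a Jacobi field on the cover which behaves like $\Re P^{k/d}$. This function is harmonic on $\C^m$ and homogeneous of degree $1+1/d$, whereas a Jacobi field must have degree exactly one. There is thus an obstruction, but it is only of size $1/d$.

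(3). Seen from each sheet, the term $-R\bz$ moves the branch point by a distance $R$, and this lowers the relevant eigenvalue. The two effects have opposite signs, and they cancel for a suitable $R$ of order $1/d$.

(4). All estimates must be uniform in $d$, although the geometry of \eqref{E:enneper} degenerates. We never invert its Jacobi operator. We solve instead a characteristic initial value problem in $\zeta$ and $\bz$, in an algebra of power series where the estimates do not depend on $d$. The resulting disc is matched with a graph along an annulus.

Enneper's surface serves as a neck in Wente's tori (see \cite{K3}), and its relation to branch points is discussed in \cite{An}. The complex characteristic problem goes back to Lewy \cite{Le}. The dependence of two-valued eigenfunctions on their branch set is studied in \cite{TW}. The substitute kernel, and its elimination by varying a geometric parameter, follow \cite{K1,K3,BK}.

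\subsection*{Organization of the presentation}
Section \ref{S:B} describes the covers and the reduced equations, and Section \ref{S:L} contains the linear theory. The two building blocks are constructed in Section \ref{S:BB} and matched in Section \ref{S:I}. Section \ref{S:G} computes the obstruction, and Section \ref{S:M} proves the Main Theorem. Appendix \ref{S:A} contains the estimates for power series.

\subsection*{Preliminaries}
Mean curvature is the average of the principal curvatures. By scaling and choice of orientation we assume $H=h\ge0$ and $\kappa=1-h^2$. We write
\[
d=2k-1,\qquad \delta=\frac1k,\qquad s=\frac kd=\frac1{2-\delta},\qquad\text{so that}\quad 2s-1=s\delta .
\]
The constant $r\in(0,1/8)$ is small in terms of $m$ and $h$ only, and $d$ is always large. Constants denoted $C_0$ depend only on $m$ and $h$. Constants denoted $C$, and those implicit in $O(\cdot)$, may also depend on $r$, but never on $d$. Subscripts record any further dependence. We fix a H\"older exponent $\gamma\in(0,1)$.

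\section{Brieskorn Manifolds}\label{S:B}

\subsection*{The ambient spaces}
Define $\phi$ near $0$ by $e^{-\phi(t)}=\cosh t-h\sinh t$. For small $t_0$ let $N=\Sph^n\times(-t_0,t_0)$ carry the metric $e^{2\phi(t)}(g_{\Sph^n}+dt^2)$. Since $(1-\phi'^2)e^{-2\phi}=1-h^2$, this is a neighborhood of a geodesic sphere in the space form of curvature $1-h^2$. That sphere is $\{t=0\}$, and its mean curvature is $\phi'(0)=h$. A graph $t=v$ has mean curvature $h$ exactly when
\[
\cM(v):=\operatorname{div}\frac{\nabla v}{\sqrt{1+|\nabla v|^2}}-\frac{n\phi'(v)}{\sqrt{1+|\nabla v|^2}}+nhe^{\phi(v)}
\]
vanishes. Using $\phi''=\phi'^2-1$ we find
\begin{equation}\label{E:Q}
\cM(v)=Lv+\tfrac{nh}2\bigl(v^2+|\nabla v|^2\bigr)+\text{terms of order at least three},\qquad L:=\Delta+n .
\end{equation}

\subsection*{The orbit space}
Regard $\Sph^n$ as the unit sphere of $\C^m$ and let $K=\Sph^n\cap\{P=0\}$. This is a single orbit of $O(m)$, the manifold of orthonormal two-frames. Define $w:\Sph^n\to\{|w|\le1\}$ by $P=2w/(1+|w|^2)$, and put
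\[
x=|w|,\qquad \sigma=|P|=\frac{2x}{1+x^2},\qquad V=\Bigl(\frac{1-x^2}{1+x^2}\Bigr)^{m-2}.
\]

\begin{lemma}\label{L:orbit}
The map $(w,z)\mapsto(z+w\bar z)/\sqrt{1+|w|^2}$ is an equivariant diffeomorphism from $\{|w|<1\}\times K$ onto $\{x<1\}\subset\Sph^n$, compatible with the function $w$. The orbit metric is $(1+|w|^2)^{-2}|dw|^2$, and the volume of the orbits in $\{x<1\}$ is a constant multiple of $V$.
\end{lemma}

\begin{proof}
For $z\in K$ we have $|z+w\bar z|^2=1+|w|^2$ and $P(z+w\bar z)=2w$. The inverse map recovers $z$ from $z'$ by normalizing $z'-w\bar z'$.

The real and imaginary parts of $P$ satisfy $\nabla P_i\cdot\nabla P_j=4(\delta_{ij}-P_iP_j)$ and $\Delta P_i=-4mP_i$ on $\Sph^n$. The first identity says that the orbit space is a hemisphere of radius $1/2$, with stereographic coordinate $w$. The Laplacian of this hemisphere takes $P_i$ to $-8P_i$. Hence the logarithm of the orbit volume has derivative $-4(m-2)P_i$ along $\nabla P_i$, and so does $\log V=\frac{m-2}2\log(1-|P|^2)$.
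\end{proof}

\subsection*{The branched covers}
Flowing along $(z_0,z)\mapsto(\lambda^2z_0,\lambda^dz)$, $\lambda>0$, we identify
\[
M_d=\{(z_0,z)\in\C\times\Sph^n: z_0^d=P(z)\}.
\]
Away from $\{z_0=0\}$ the projection to $\Sph^n$ is a covering, and we use it to pull back the metric and the functions $x,\sigma,V$. The graph of a function $v$ on a part of $M_d$ is the map $(z_0,z)\mapsto(z,v)\in N$. By \ref{L:orbit}, $\{x<1\}\subset M_d$ is the product of $K$ with a disc. On this disc we use the coordinate $\zeta$ for which $\arg\zeta=\arg z_0$ and the projection is
\[
w=w_0(\zeta):=r\zeta^d .
\]
Thus $\{x\le r\}$ corresponds to $|\zeta|\le1$. For $\zeta\neq0$ we write
\[
\zeta=e^{\delta(\ell+i\varphi)},\qquad\text{so that}\qquad x=re^{\ell/s},\quad \arg w_0=\varphi/s .
\]

\begin{definition}
A function on a part of $M_d$ is \emph{symmetric} if it depends only on $(x,\varphi)$ and is even and $2\pi$-periodic in $\varphi$.
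\end{definition}

The maps $(z_0,z)\mapsto(e^{2i\theta}z_0,e^{id\theta}z)$ and $(z_0,z)\mapsto(\bar z_0,\bar z)$ are isometries. Therefore $L$ and $\cM$ preserve symmetric functions.

\subsection*{The parametric equation}
Put
\[
b=e^{n\phi(t)}V,\qquad a=(1+|w|^2)^{-2}b,\qquad \lambda_\pm=\phi'(t)\pm he^{\phi(t)},
\]
and note that $\lambda_-=-t+O(t^2)$. For a map $X=(w,t)$ defined on a disc we consider the system
\begin{equation}\label{E:H}
\begin{aligned}
w_{\zeta\bz}&=-\frac{a_w}a\,w_\zeta w_{\bz}+\frac{b_{\bar w}}a\,t_\zeta t_{\bz}-\frac n2\bigl(\lambda_-w_\zeta t_{\bz}+\lambda_+t_\zeta w_{\bz}\bigr),\\
t_{\zeta\bz}&=-\frac{V_\zeta t_{\bz}+t_\zeta V_{\bz}}{2V}-\frac n2\phi'\,t_\zeta t_{\bz}+\frac{na}{4b}\bigl(\lambda_-w_\zeta\bar w_{\bz}+\lambda_+\bar w_\zeta w_{\bz}\bigr),
\end{aligned}
\end{equation}
where $V_\zeta=V_ww_\zeta+V_{\bar w}\bar w_\zeta$. In terms of $\mathbf X=(w,\bar w,t)$ it has the form
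\begin{equation}\label{E:form}
\mathbf X_{\zeta\bz}=\Gamma(\mathbf X)(\mathbf X_\zeta,\mathbf X_{\bz}),
\end{equation}
where $\Gamma$ is bilinear and its entries are power series in $w,\bar w,t$ with real coefficients, convergent near the origin. The system is invariant under rotations of $\zeta$ and of $w$.

\begin{lemma}\label{L:H}
If $X$ solves \eqref{E:H}, then $\Phi:=a\,w_\zeta\bar w_\zeta+b\,t_\zeta^2$ is holomorphic. If moreover $\Phi\equiv0$ and $\mathbf X_\zeta$ has no zeros, then $X\times\mathrm{id}_K$ is an immersion into $N$ of mean curvature $h$. The orientation is that of a graph wherever $|w_\zeta|>|w_{\bz}|$.
\end{lemma}

\begin{proof}
Substitution gives $\Phi_{\bz}=0$. The system is the Euler--Lagrange system of
\[
\int a\bigl(|w_\zeta|^2+|w_{\bz}|^2\bigr)+2b|t_\zeta|^2-\Lambda\bigl(|w_\zeta|^2-|w_{\bz}|^2\bigr),\qquad \Lambda_t=nhe^\phi a .
\]
The first two terms form the Dirichlet energy for the metric $a|dw|^2+b\,dt^2$. Under the hypotheses $X$ is a conformal immersion, so the Dirichlet energy and the area in this metric have the same first variation at $X$. By \ref{L:orbit}, up to a common constant factor, that area is the volume of the hypersurface $X\times\mathrm{id}_K$, and the last term is $nh$ times the enclosed volume. The mean curvature is an invariant function, so invariant variations suffice to show that it equals $h$.
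\end{proof}

\section{Linear theory on the covers}\label{S:L}

\subsection*{Separation of variables}
We have $L(y(x)\cos j\varphi)=(L_{js}y)\cos j\varphi$, where
\[
L_\nu y=(1+x^2)^2\Bigl(\frac{(xVy')'}{xV}-\frac{\nu^2}{x^2}y\Bigr)+ny .
\]
Let $d\mu=xV(1+x^2)^{-2}dx$ and $\cW[y_1,y_2]=xV(y_1y_2'-y_2y_1')$. If $y_1\cos j\varphi$ and $y_2\cos j\varphi$ are $C^2$ on $\{x\ge\rho\}\subset M_d$, Green's formula on that compact domain gives
\begin{equation}\label{E:green}
\cW[y_1,y_2](\rho)=-\int_\rho^1\bigl(y_1L_{js}y_2-y_2L_{js}y_1\bigr)\,d\mu .
\end{equation}
Since $P^\nu$ is locally harmonic and homogeneous of degree $2\nu$ on $\C^m$,
\begin{equation}\label{E:sigma}
L_\nu\sigma^\nu=-(2\nu-1)(2\nu+n)\,\sigma^\nu .
\end{equation}
The substitution $y=\sigma^\nu F(\sigma^2)$ turns $L_\nu y=0$ into the hypergeometric equation. With $A=(2\nu-1)/4$ and $B=(2\nu+n)/4$, the solutions regular at $x=0$ and at $x=1$ are respectively
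\[
I_\nu=\sigma^\nu\,{}_2F_1(A,B;\nu+1;\sigma^2),\qquad O_\nu=\sigma^\nu\,{}_2F_1\bigl(A,B;\tfrac{m-1}2;1-\sigma^2\bigr).
\]
For $\nu\ge1/2$ both series have nonnegative coefficients, so $I_\nu$ and $O_\nu$ are positive on $(0,1)$. For $\nu=s$ we have $A=O(\delta)$, and hence
\begin{equation}\label{E:Is}
I_s=\sigma^s(1+O(\delta))\ \text{ on }[0,r],\qquad O_s=\sigma^s(1+O(\delta))\ \text{ on }[r/2,1],
\end{equation}
with the same bounds for derivatives of the error terms.

\begin{lemma}\label{L:theta}
If $r$ is small, then $I_0$ and $O_0$ do not vanish on $(0,r]$, and the numbers
\[
\theta_\nu:=\frac{I_\nu(r/2)\,O_\nu(r)}{I_\nu(r)\,O_\nu(r/2)}
\]
satisfy $\theta_0\neq1$, $\ \theta_s=1+O(\delta)$, and $0<\theta_\nu\le1-1/C$ for all $\nu\ge1$.
\end{lemma}

\begin{proof}
We have $I_0(0)=1$. If $O_0$ were a multiple of $I_0$, it would define an invariant solution of $Lv=0$ on $\Sph^n$, that is, a nonzero invariant linear function. There is none, so $O_0$ grows logarithmically as $x\to0$. For small $r$ neither function vanishes on $(0,r]$, and $O_0/I_0$ is strictly monotone there. Thus $\theta_0\ne1$. The claim for $\theta_s$ follows from \eqref{E:Is}.

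Let $\nu\ge1$. The factors $\sigma^\nu$ cancel in $\theta_\nu$, and the series in $O_\nu$ is nonincreasing in $x$. Write $F(\xi)=\sum c_l\xi^l$ for the series in $I_\nu$. Since $A\ge1/4$ and $B\ge(\nu+1)/2$,
\[
(l+1)c_{l+1}=\frac{(A+l)(B+l)}{\nu+1+l}\,c_l\ge\frac{c_l}8 .
\]
Hence $F'\ge F/8$, and $\theta_\nu\le\exp\bigl(-(\sigma(r)^2-\sigma(r/2)^2)/8\bigr)$.
\end{proof}

\subsection*{The Dirichlet problem}
Let $\Omega=\{x\ge r/2\}\subset M_d$. It is a Riemannian covering of a fixed domain in $\Sph^n$. We define H\"older norms on $\Omega$ by taking suprema over balls of a fixed radius.

\begin{lemma}\label{L:dir}
For symmetric $E\in C^{0,\gamma}(\Omega)$ and $\psi\in C^{2,\gamma}(\partial\Omega)$ there is a unique symmetric $v$ with $Lv=E$ and $v|_{\partial\Omega}=\psi$. It satisfies $\|v\|_{C^{2,\gamma}}\le C(\|E\|_{C^{0,\gamma}}+\|\psi\|_{C^{2,\gamma}})$.
\end{lemma}

\begin{proof}
We may assume $\psi=0$. By the Fredholm alternative it is enough to prove the estimate. By the local Schauder estimates and periodicity, it is enough to bound $v$ by $E$ in $L^2(d\mu\,d\varphi)$ over one period. We do this for each term of $v=\sum y_j\cos j\varphi$.

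For $j=0$ the problem does not depend on $d$. Its kernel is trivial by \eqref{E:green}, because $O_0(r/2)\ne0$. For $j\ge1$ we have $js>1/2$. Writing $y_j=\sigma^{1/2}z$ and using $L_{1/2}\sigma^{1/2}=0$, we get
\[
-\int y_jL_{js}y_j\,d\mu\ \ge\ -\int y_jL_{1/2}y_j\,d\mu=\int_{r/2}^1xV\sigma\,z'^2\,dx\ \ge\ \frac1C\int y_j^2\,d\mu .
\]
The last step holds because $z(r/2)=0$ and $V$ is nonincreasing, so that $V(x)z(x)^2\le\int_{r/2}^xVz'^2$.
\end{proof}

\begin{definition}[The substitute kernel]
Fix a smooth function $\omega_0\ge0$, not identically zero and supported in $(1/3,2/3)$. Put $\omega=\omega_0(x)\cos\varphi$.
\end{definition}

\begin{lemma}\label{L:beta}
The symmetric solution of $Lv=\omega$, $v|_{\partial\Omega}=0$, equals $-\beta\cos\varphi$ on $\{x=r\}$, where $1/C\le\beta\le C$.
\end{lemma}

\begin{proof}
Write $v=-y\cos\varphi$. By \eqref{E:green}, $\cW[O_s,y]=\int O_s\omega_0\,d\mu$ on $[r/2,r]$. Therefore
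\[
\beta=y(r)=O_s(r)\int O_s\omega_0\,d\mu\int_{r/2}^r\frac{dx}{xVO_s^2},
\]
and we apply \eqref{E:Is}.
\end{proof}

\section{The Building Blocks}\label{S:BB}

\subsection*{Function spaces and parameters}
Let $\cB$ be the Banach algebra of series $F=\sum_{p,q\ge0}F_{pq}\zeta^p\bz^q$ with real coefficients and finite norm
\[
\|F\|=\sum\bigl(1+\delta(p+q)\bigr)|F_{pq}| .
\]
The \emph{pure part} of $F$ is the sum of its terms with $pq=0$. Let $\cX$ be the space of pairs $(w,t)\in\cB^2$ such that $t$ is real valued and
\[
w(e^{2\pi i\delta}\zeta)=e^{-2\pi i\delta}w(\zeta),\qquad t(e^{2\pi i\delta}\zeta)=t(\zeta).
\]
We give $\cX$ the norm $\|w\|+\|t\|$. It contains $X_0=(w_0,0)$, which solves \eqref{E:H} and has norm at most $3r$.

Let $\cA$ be the Banach algebra of functions $g=\sum g_je^{ij\varphi}$ with $\|g\|_\cA=\sum(1+|j|)|g_j|<\infty$. For real and even $g\in\cA$ we put
\[
f_g(\zeta)=\sum_{j\ge0}g_j\zeta^{jk},\qquad \hat g=f_g(\zeta)+f_g(\bz)-g_0,\qquad\text{so that}\quad \|\hat g\|=\|g\|_\cA .
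\]

\begin{definition}[The parameters]\label{D:P}
Define $\epsilon_*>0$ by $\epsilon_*^2=2rm\int_0^1\sigma\,d\mu$. Let $\uC$ be a constant, chosen in \ref{L:D}, and assume $\uC\delta\le1$. We let $\cP$ be the set of triples $(\epsilon,g^\perp,c)$, where $\epsilon\in[\epsilon_*/2,2\epsilon_*]$, $c\in\R$, and $g^\perp\in\cA$ is real and even, with
\[
g^\perp_1=0,\qquad \|g^\perp\|_\cA+|c|\le\uC\delta^2 .
\]
For such a triple we write $g=2\delta\epsilon\cos\varphi+g^\perp$ and $R=\epsilon^2/(rd)$.
\end{definition}

Thus $\|g\|_\cA+|c|+R\le C\delta$. Here and until the end of \ref{L:D}, no constant depends on $\uC$.

\subsection*{Enneper discs}
By \ref{P:goursat}, a small solution of \eqref{E:H} in $\cX$ can be prescribed through its pure part $Y$. We denote it by $\cS(Y)$. Let $a_0=a(w_0,\bar w_0,0)$. The linearization of \eqref{E:H} at $X_0$ decouples into
\begin{equation}\label{E:lin}
\partial_\zeta(a_0\dot w_{\bz})=0,\qquad L\dot t=0,
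\end{equation}
where the second equation has been divided by the conformal factor of $w_0$. Its solution with pure part $\hat g$ is
\begin{equation}\label{E:J}
\cJ g=\sum_jg_j\,(2r)^{-|j|s}I_{|j|s}(x)\,e^{ij\varphi}.
\end{equation}
Indeed each term is a power series solution with the right pure part, and such a solution is unique. By \ref{P:goursat}, $\|\cJ g-\hat g\|\le C_0r\|g\|_\cA$. For small $r$ the numbers $\tau_j:=(2r)^{-js}I_{js}(r)$, $j\ge0$, therefore lie in $[1/2,3/2]$.

\begin{prop}[Enneper discs]\label{P:disc}
For each triple in $\cP$ there is a solution $X_g=(w_g,t_g)\in\cX$ of \eqref{E:H} which is a conformal immersion of $\{|\zeta|<1\}$ and satisfies
\begin{equation}\label{E:disc}
\|w_g-w_0+R\bz\|+\|t_g-\cJ g\|\le C\delta^2 .
\end{equation}
Each coefficient of $X_g$ depends continuously on finitely many coefficients of $g$.
\end{prop}

\begin{proof}
We take $X_g=\cS(w_0+\xi(\bz),\hat g)$, where $\xi(\zeta)=\sum_{j\ge0}\xi_j\zeta^{jk+1}$ is chosen to make $X_g$ conformal.

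By \ref{L:H} the series $\Phi$ does not involve $\bz$, so it can be computed by setting $\bz=0$. There $\mathbf X=(r\zeta^d,\xi(\zeta),f_g(\zeta))$. Since $d-1=2k-2$, the equation $\Phi\equiv0$ becomes
\begin{equation}\label{E:ric}
\xi'=-(1+r\zeta^d\xi)^2\,Q,\qquad Q:=\frac{(f_g')^2}{rd\,\zeta^{d-1}}=\frac{k^2}{rd}\Bigl(\sum_{j\ge1}jg_j\zeta^{(j-1)k}\Bigr)^2 .
\end{equation}
Let $|\cdot|_1$ denote the sum of the absolute values of the coefficients. Then $Q(0)=R$ and $|Q|_1\le Ck\|g\|_\cA^2\le C\delta$. If $F$ is a series in $\zeta^k$ without constant term, then $\|\int_0^\zeta F\|\le2\delta|F|_1$. Hence
\[
\xi\longmapsto-R\zeta-\int_0^\zeta\bigl((1+r\zeta^d\xi)^2Q-R\bigr)
\]
is a contraction of the unit ball of the series of the above form. Its fixed point solves \eqref{E:ric} and satisfies $\|\xi+R\zeta\|\le C\delta^2$. Equation \eqref{E:ric} determines the coefficients of $\xi$ recursively, and with \ref{P:goursat} this gives the continuity statement.

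Taylor's theorem for $\cS$ now gives $X_g=X_0+(\dot w,\cJ g)+O(\delta^2)$ in $\cX$, where $\dot w$ solves \eqref{E:lin} with pure part $-R\bz$. This means $a_0\dot w_{\bz}=-R$. Writing $1/a_0=1+\sum_{l\ge1}\alpha_l|w_0|^{2l}$, we get
\[
\dot w=-R\bz\Bigl(1+\sum_{l\ge1}\frac{\alpha_l|w_0|^{2l}}{1+ld}\Bigr).
\]
Thus $\|\dot w+R\bz\|\le CR\delta$, and \eqref{E:disc} follows.

It remains to exclude branch points. Regard $\zeta$ and $\bz$ as independent variables in the unit bidisc. For fixed $\zeta$, \eqref{E:form} is a linear ordinary differential equation for $\mathbf X_\zeta$ as a function of $\bz$. A zero of $\mathbf X_\zeta$ therefore forces a zero of
\[
\mathbf X_\zeta(\zeta,0)=\bigl(rd\,\zeta^{d-1},\ \xi'(\zeta),\ f_g'(\zeta)\bigr).
\]
The first entry vanishes only at $\zeta=0$, where the second equals $-R\ne0$.
\end{proof}

Away from its center the disc is a graph over $M_d$. For $\zeta\neq0$ with $w_g/w_0$ close to $1$ we define
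\[
\Theta(\ell+i\varphi)=\ell+i\varphi+s\log(w_g/w_0),\qquad\text{so that}\qquad w_0\circ\Theta=w_g .
\]

\begin{lemma}\label{L:graph}
Let $\rho\in(0,r/4]$ and let $d$ be large in terms of $\rho$. On $\{\rho/2\le x\le r\}$ the map $\Theta$ is a diffeomorphism onto its image, and $\|\Theta-\mathrm{id}\|_{C^1}\le C_\rho\delta$. The function $v_g:=t_g\circ\Theta^{-1}$ is symmetric and solves $\cM(v_g)=0$ between $\{x=\rho\}$ and $\Theta(\{x=r\})$. Moreover
\[
\|v_g\|_{C^1}\le C_\rho\delta,\qquad \|v_g-\cJ g\|_{C^3(\rho\le x\le3r/4)}\le C_\rho\delta^2 .
\]
\end{lemma}

\begin{proof}
The function $w_g/w_0$ is $2\pi$-periodic in $\varphi$, and it is replaced by its conjugate under $\varphi\mapsto-\varphi$. By \eqref{E:disc} and \ref{L:norms}(1), both $\Theta-\mathrm{id}$ and $t_g$ are $O_\rho(\delta)$ in $C^1$ on the strip $\{\rho/2\le x\le r\}$, and in $C^4$ where $x\le7r/8$. The strip is convex in the coordinates $(\ell,\varphi)$, so $\Theta$ is injective. The equation follows from \ref{L:H}. The last estimate follows from \eqref{E:disc} and $v_g-t_g=O_\rho(\delta^2)$ in $C^3$.
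\end{proof}

\subsection*{Graphs over the cover}
\begin{prop}\label{P:outer}
For each triple in $\cP$ there is a unique small symmetric $v\in C^{2,\gamma}(\Omega)$ with
\[
\cM(v)=c\,\omega\ \text{ on }\Omega,\qquad v=v_g\ \text{ on }\partial\Omega .
\]
It depends continuously on $c$ and on its boundary values. If $v^{\rm lin}$ is the symmetric solution of $Lv^{\rm lin}=c\,\omega$ with boundary values $\cJ g$, then
\[
\|v-v^{\rm lin}\|_{C^{2,\gamma}(\Omega)}\le C\delta^2,\qquad \|v\|_{C^{2,\gamma}(\Omega)}+\|v\|_{C^3(3r/4\le x\le2r)}\le C\delta .
\]
\end{prop}

\begin{proof}
The data are $O(\delta)$, and the two sets of boundary values differ by $O(\delta^2)$, by \ref{L:graph}. Apply the contraction principle, using \ref{L:dir} and \eqref{E:Q}. The $C^3$ bound follows from interior Schauder estimates.
\end{proof}

\section{The Initial Hypersurfaces}\label{S:I}

The two building blocks agree along $\{x=r/2\}$. Their mismatch along the boundary of the disc is the real, even, $2\pi$-periodic function
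\[
\cD=\sum\cD_je^{ij\varphi}:=(t_g-v\circ\Theta)\big|_{x=r}.
\]

\begin{lemma}\label{L:D}
Define $\tilde c=c-2\cD_1/\beta$, and define an even function $\tilde g^\perp$ by
\[
\tilde g^\perp_1=0,\qquad \tilde g^\perp_j=g_j-\frac{\cD_j}{\tau_j(1-\theta_{js})}\quad(j=0,2,3,\dots).
\]
Then $\|\tilde g^\perp\|_\cA+|\tilde c|\le C\delta^2$, with $C$ independent of $\uC$. We fix $\uC$ to be this constant.
\end{lemma}

\begin{proof}
We estimate restrictions to $\{x=r\}$ in the norm of $\cA$. By \eqref{E:disc} and \ref{L:norms}(2), $t_g-\cJ g=O(\delta^2)$ and $\Theta-\mathrm{id}=O(\delta)$. By \ref{P:outer} and \ref{L:norms}(3), $v\circ\Theta-v=O(\delta^2)$ and $v-v^{\rm lin}=O(\delta^2)$. Hence $\cD=\cJ g-v^{\rm lin}+O(\delta^2)$.

Let $j\ge0$. The $j$th coefficient of $\cJ g$ at $x=r$ is $\tau_jg_j$. For $c=0$ the $j$th coefficient of $v^{\rm lin}$ is the multiple of $O_{js}$ which agrees with that of $\cJ g$ at $x=r/2$. Its value at $x=r$ is $\theta_{js}\tau_jg_j$. By \ref{L:beta}, we conclude that
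\[
\cD=\sum_j\tau_{|j|}(1-\theta_{|j|s})\,g_je^{ij\varphi}+\beta c\cos\varphi+O(\delta^2).
\]
By \ref{L:theta} the terms with $j=\pm1$ in the sum are $O(\delta^2)$. For the other $j$ the factor $\tau_{|j|}(1-\theta_{|j|s})$ is bounded away from zero, since $js>1$ for $j\ge2$. The estimate follows.
\end{proof}

\begin{prop}\label{P:glue}
If $\cD=0$, then $v=v_g$ wherever both are defined, and the building blocks form an equivariant immersion of $M_d$ into $N$. If also $c=0$, this immersion has mean curvature $h$.
\end{prop}

\begin{proof}
Consider the region between $\{x=r/2\}$ and $\Theta(\{x=r\})$. It lies in $\{x\le2r\}$, where $\omega=0$. Both functions solve $\cM=0$ there, and both are $O(\delta)$ in $C^1$ up to the boundary. Their difference $e$ vanishes on the boundary. We multiply $\cM(v)-\cM(v_g)=0$ by $e$, integrate, and use the Poincar\'e inequality in the $x$ direction. For large $d$ this gives
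\[
\tfrac12\int|\nabla e|^2\le(n+1)\int e^2\le C_0r^2\int|\nabla e|^2 .
\]
For small $r$ we conclude that $e=0$. We write $v$ for the function, now defined on $\{x\ge r/8\}$, which extends both.

Let $\chi(x)$ be a cutoff function equal to $1$ for $x\le r/3$ and to $0$ for $x\ge r/2$. Then $\tilde\Theta=\mathrm{id}+\chi\cdot(\Theta-\mathrm{id})$, acting trivially on the factor $K$, is a diffeomorphism from $\{x\ge r/4\}$ onto its image. On $\{x\ge r/4\}$ we use the graph of $v$ composed with $\tilde\Theta$. On $\{x\le r/3\}$ we use $X_g\times\mathrm{id}_K$. The two definitions agree on the overlap, and by \ref{L:H} and \ref{P:disc} they define an immersion. The orientations agree, so the last statement follows from \ref{L:H} and \ref{P:outer}.
\end{proof}

\section{The Geometric Principle}\label{S:G}

We now show that the coefficient $c$ of the substitute kernel is controlled by the size $\epsilon$ of the Enneper disc.

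\begin{prop}\label{P:c}
Consider a sequence $d\to\infty$ and triples in $\cP$ with $\cD=0$, such that $\epsilon\to\epsilon_\infty$ and $c/\delta^2\to c_\infty$. Then
\[
c_\infty\int_0^1\omega_0\,\sigma^{1/2}\,d\mu=\frac{2\epsilon_\infty}{(2r)^{3/2}}\bigl(\epsilon_\infty^2-\epsilon_*^2\bigr).
\]
\end{prop}

\begin{proof}
Put $u=\sigma^s\cos\varphi$ and $\alpha=2\epsilon(2r)^{-s}$. Along the sequence
\[
\alpha\to\alpha_\infty:=2\epsilon_\infty(2r)^{-1/2},\qquad R/\delta\to R_\infty:=\epsilon_\infty^2/(2r).
\]
By \ref{L:graph} and \ref{P:glue}, for each fixed $\rho>0$ the function $v$ is eventually defined on $\{x\ge\rho\}$ and solves $\cM(v)=c\,\omega$ there.

By \eqref{E:Is}, \eqref{E:J} and \eqref{E:disc},
\begin{equation}\label{E:tg}
|t_g-\delta\alpha u|\le C\delta^2\qquad\text{on the whole disc }|\zeta|\le1 .
\end{equation}
The same facts and \ref{L:graph} show that $v-\delta\alpha u$ is $O_\rho(\delta^2)$ in $C^3(\rho\le x\le3r/4)$. On $\Omega$ we have $L(v-\delta\alpha u)=O(\delta^2)$ in $C^{0,\gamma}$, by \eqref{E:Q} and \eqref{E:sigma}. Using \ref{L:dir} we conclude that
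\begin{equation}\label{E:vu}
\|v-\delta\alpha u\|_{C^{2,\gamma}(x\ge\rho)}\le C_\rho\delta^2 .
\end{equation}
Define
\[
y_\delta(x)=\frac1{\pi\delta^2}\int_{-\pi}^\pi(v-\delta\alpha u)\cos\varphi\,d\varphi .
\]
By \eqref{E:vu}, a subsequence converges in $C^1_{\rm loc}(0,1)$ to a function $y$. We compute the behavior of $y$ at $x=0$ in two ways.

\emph{From the equation.} The function $u^2+|\nabla u|^2$ is a combination of $\cos^2\varphi$ and $\sin^2\varphi$, so it is orthogonal to $\cos\varphi$. Therefore \eqref{E:Q}, \eqref{E:sigma} and \eqref{E:vu} give, on $[\rho,1]$,
\[
L_sy_\delta=\frac c{\delta^2}\,\omega_0+\alpha\,s(2s+n)\,\sigma^s+O_\rho(\delta).
\]
Here $s(2s+n)\to m$. We apply \eqref{E:green} to $\sigma^s$ and $y_\delta$, note that $L_s\sigma^s=O(\delta)$, and pass to the limit. This gives
\[
-\cW[\sigma^{1/2},y](\rho)=\int_\rho^1\bigl(c_\infty\omega_0\sigma^{1/2}+m\alpha_\infty\sigma\bigr)d\mu .
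\]
Since $(y/\sigma^{1/2})'=\cW[\sigma^{1/2},y]/(xV\sigma)$ and $xV\sigma\sim2x^2$ as $x\to0$, we obtain
\begin{equation}\label{E:first}
\lim_{x\to0}(2x)^{1/2}y(x)=c_\infty\int_0^1\omega_0\sigma^{1/2}d\mu+m\alpha_\infty\int_0^1\sigma\,d\mu .
\end{equation}

\emph{From the Enneper disc.} Fix a small $x>0$ and let $|\varphi|\le\pi$. Let $\zeta$ be the point which $\Theta$ takes to $(x,\varphi)$, and put $w=w_g(\zeta)=xe^{i\varphi/s}$. Since $\zeta=e^{\delta(\ell'+i\varphi')}$ with $\ell'$ and $\varphi'$ bounded in terms of $x$, we have $\bz=1+O_x(\delta)$. Thus \eqref{E:disc} gives
\[
w_0(\zeta)=w+R+O_x(\delta^2).
\]
Near this point $u=(1+|w|^2)^{-s}\Re(2w)^s$, on the branch determined by $\varphi$. Hence \eqref{E:tg} gives
\[
v(x,\varphi)=t_g(\zeta)=\delta\alpha\Bigl(u+R\,\frac{\partial u}{\partial\Re w}\Bigr)(x,\varphi)+O_x(\delta^3)+O(\delta^2),
\]
where the constant in the last term does not depend on $x$. For $s=1/2$ we have $\partial u/\partial\Re w=(2x)^{-1/2}\cos\varphi+O(1)$. Letting $\delta\to0$, we find
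\[
y(x)=\alpha_\infty R_\infty(2x)^{-1/2}+O(1)\qquad\text{as }x\to0 .
\]
The limit in \eqref{E:first} is therefore $\alpha_\infty R_\infty$. Since $m\int\sigma\,d\mu=\epsilon_*^2/(2r)$, the proposition follows.
\end{proof}

\section{The Main Theorem}\label{S:M}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $d$ be large. We give $\cP$ the topology induced by the norm $|\epsilon|+\sum|g_j^\perp|+|c|$. Because of the weight in $\|\cdot\|_\cA$, the set $\cP$ is compact and convex, and convergence in $\cP$ is equivalent to convergence of each coefficient. Let $\tilde\epsilon$ be the point of $[\epsilon_*/2,2\epsilon_*]$ nearest to $\epsilon-c$. By \ref{L:D},
\[
(\epsilon,g^\perp,c)\longmapsto(\tilde\epsilon,\tilde g^\perp,\tilde c)
\]
maps $\cP$ into itself.

This map is continuous. Indeed, if a sequence converges in $\cP$, then by \ref{P:disc} the discs $X_g$ are bounded in $\cX$ and converge coefficientwise. They therefore converge uniformly on the closed disc and smoothly in its interior. It follows that the functions $v$ converge in $C^{2,\gamma}(\Omega)$ and that the functions $\cD$ converge uniformly. Hence each coefficient of the image converges.

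By Schauder's theorem \cite[Theorem 11.1]{GT} there is a fixed point. At a fixed point $\cD=0$, and one of the following holds:
\[
c=0;\qquad\quad \epsilon=\epsilon_*/2\ \text{ and }\ c>0;\qquad\quad \epsilon=2\epsilon_*\ \text{ and }\ c<0 .
\]
Suppose the second alternative occurs for infinitely many $d$. Since $|c|\le\uC\delta^2$, along a subsequence $c/\delta^2\to c_\infty\ge0$. But \ref{P:c} gives $c_\infty<0$. The third alternative is excluded in the same way. Hence $c=0$ for all large $d$.

By \ref{P:glue} we obtain an equivariant immersion of $M_d$ with mean curvature $h$, which is smooth by elliptic regularity. It contains a $C^1$-small graph over the $d$-fold cover $\Omega$, so its volume is at least $d/C$.
\end{proof}

\appendix

\section{The characteristic initial value problem}\label{S:A}

\begin{prop}\label{P:goursat}
There is $\varepsilon_0>0$, depending only on $m$ and $h$, with the following property. If $Y\in\cX$ equals its pure part and $\|Y\|<\varepsilon_0$, then \eqref{E:H} has a unique solution $X=\cS(Y)\in\cX$ with pure part $Y$ and $\|X\|\le2\varepsilon_0$. The map $\cS$ is smooth, and
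\[
\|D\cS(Y)-\mathrm{id}\|\le C_0\|Y\|,\qquad \|D^2\cS(Y)\|\le C_0 .
\]
Each coefficient of $X$ is a continuous function of finitely many coefficients of $Y$.
\end{prop}

\begin{proof}
For $F,G,U\in\cB$ let $T(U,F,G)$ be the series with vanishing pure part whose mixed derivative $\partial_\zeta\partial_{\bz}$ is $UF_\zeta G_{\bz}$. Suppose that $U,F,G$ are monomials with product $\zeta^p\bz^q$, that $F$ has degree $p'$ in $\zeta$, and that $G$ has degree $q'$ in $\bz$. Then $T(U,F,G)=0$ if $p'q'=0$, and otherwise
\[
T(U,F,G)=\frac{p'q'}{pq}\,\zeta^p\bz^q,\qquad \frac{p'q'}{pq}\le1 .
\]
The weight $1+\delta(p+q)$ is submultiplicative, so $\|T(U,F,G)\|\le\|U\|\,\|F\|\,\|G\|$ for every $d$.

By \eqref{E:form} the problem is equivalent to $X=Y+\mathcal G(X)$. Here each component of $\mathcal G(X)$ is a finite sum of terms $T(U,F,G)$, in which $U$ is an entry of $\Gamma(\mathbf X)$ and $F,G\in\{w,\bar w,t\}$. Complex conjugation acts on $\cB$ isometrically, by exchanging $p$ and $q$. The entries of $\Gamma$ are convergent power series with real coefficients, so they define smooth maps on a ball in $\cX$ whose radius does not depend on $d$. The second equation in \eqref{E:H} is real, and the system is invariant under rotations, so $\mathcal G$ takes values in $\cX$. We have
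\[
\|\mathcal G(X)\|\le C_0\|X\|^2,\qquad \|D\mathcal G(X)\|\le C_0\|X\|,\qquad \|D^2\mathcal G(X)\|\le C_0 .
\]
The contraction principle and the implicit function theorem give existence, uniqueness and the estimates. Finally, \eqref{E:form} expresses each coefficient of $X$ with $pq\neq0$ continuously in terms of coefficients of lower total degree.
\end{proof}

\begin{lemma}\label{L:norms}
The following estimates hold uniformly in $d$.
\begin{enumerate}
\item In the coordinates $(\ell,\varphi)$, a series $F\in\cB$ satisfies $\|F\|_{C^1(0<x\le r)}\le C\|F\|$ and $\|F\|_{C^4(0<x\le7r/8)}\le C\|F\|$.
\item If $(w,t)\in\cX$, then on $\{x=r\}$ we have $\|t\|_\cA\le\|t\|$ and $\|w/w_0\|_\cA\le3\|w\|/r$.
\item If $v$ is $2\pi$-periodic in $\varphi$, then its restriction to $\{x=r\}$ satisfies $\|v\|_\cA\le C\|v\|_{C^2}$. If $\eta\in\cA$ is complex valued and small, then
\[
\|v(i\varphi+\eta(\varphi))-v(i\varphi)\|_\cA\le C\|v\|_{C^3(3r/4\le x\le2r)}\|\eta\|_\cA ,
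\]
where $v$ is regarded as a function of $\ell+i\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\zeta^p\bz^q=e^{\delta(p+q)\ell+i\delta(p-q)\varphi}$. Each derivative costs a factor at most $\delta(p+q)$. For $x\le7r/8$ we have $\ell\le\frac12\log\frac78$, and the exponential absorbs any fixed power of this factor. This proves (1). The same formula gives (2), since $\delta d<2$.

For (3), let $|G|_1$ be the sum of the absolute values of the Fourier coefficients of $G$. Then $\|G\|_\cA=|G|_1+|G'|_1$, and $|G|_1\le C\|G\|_{C^1}$ by the Cauchy--Schwarz inequality. This gives the first claim. The derivative of $v(i\varphi+\eta)-v(i\varphi)$ is
\[
\bigl(v_\varphi(i\varphi+\eta)-v_\varphi(i\varphi)\bigr)+\nabla v(i\varphi+\eta)\cdot\eta' .
\]
The first term, like the undifferentiated difference, has $C^1$ norm at most $C\|v\|_{C^3}\|\eta\|_{C^1}$. The second is the product of a function with $C^1$ norm at most $C\|v\|_{C^2}$ and of $\eta'$, which satisfies $|\eta'|_1\le\|\eta\|_\cA$. Since $|\cdot|_1$ is submultiplicative and $\|\eta\|_{C^1}\le\|\eta\|_\cA$, the second claim follows.
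\end{proof}

\end{document}
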